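# Spin-wave theory for the Heisenberg antiferromagnet is asymptotic to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the spin-$S$ Heisenberg antiferromagnet on $\mathbb Z^d$, $d\ge2$, is described by the spin-wave series to every order in $1/S$. The thermodynamic limit and the limit of vanishing staggered field are taken first. The result covers the energy, the Néel order parameter, and all imaginary-time correlation functions, uniformly in positions and times. In particular, it proves Anderson's formula for the zero-point spin reduction and Oguchi's correction to the energy.

## 1. Introduction and results

Let $d\ge 2$, let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, and put $\epsilon_x=(-1)^{x_1+\dots+x_d}$. For spin $S$ and $0\le h\le1$, let
$$H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y-2dSh\sum_x\epsilon_xS^3_x .$$
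For $h>0$ the ground state $\Omega$ is unique (§2). Let $e(S)$ be the ground state energy per site at $h=0$ in the thermodynamic limit, and let
$$m(S)=\lim_{h\downarrow0}\liminf_{L\to\infty}\langle\Omega,\epsilon_xS_x^3\Omega\rangle$$
be the spontaneous staggered magnetization. With $dk$ the normalized measure on $[-\pi,\pi]^d$, put
$$b(k)=\frac1d\sum_i\cos k_i,\qquad \omega=\sqrt{1-b^2},\qquad \alpha=\frac12\int\Big(\frac1\omega-1\Big)dk,\qquad \beta=\int(1-\omega)\,dk .$$
For $d=2$, $\alpha\approx0.197$ and $\beta\approx0.158$.

### Previous results

Anderson [2] and Kubo [3] predicted $m\approx S-\alpha$ and $e\approx-dS(S+\beta)$. Oguchi [4] computed the next terms. Hamer, Zheng and Arndt [5] went one order further and observed a cancellation of infrared divergences. These computations are formal.

Rigorously, $-dS^2-S/2\le e(S)\le-dS^2$ [1]. Infrared bounds prove Néel order [6–8] except for $d=2$, $S=\frac12$, where a bootstrap proof has recently been announced [10]. Together with [9], they give $S-C\le m(S)\le S$ with a constant $C>\alpha$. To my knowledge, even $S-m(S)\to\alpha$ had not been proved.

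For the quantum *ferromagnet*, whose ground state is a product state, the leading spin-wave free energy is known [11–13]. An upper bound containing the first interaction correction is in [14].

Expansions to all orders are known for *classical* $O(N)$ models, by Bricmont, Fontaine, Lebowitz, Lieb and Spencer [15], Balaban and O'Carroll [16], and Giuliani and Ott [17]. The last paper poses the extension to reflection positive quantum systems, including the antiferromagnet, as an open problem. We solve its zero-temperature, large-spin form.

### Notation

Put $g=1/S$ and
$$N_x=S-\epsilon_xS_x^3,\qquad \psi_x^\pm=\epsilon_xS^\pm_x/\sqrt{2S}.$$
Then $H=-(1+2h)dS^2|\Lambda|+2dSK$, where
$$K=\frac1{2d}\sum_{\langle xy\rangle}\big(N_x+N_y-gN_xN_y-\psi_x^+\psi_y^--\psi^-_x\psi^+_y\big)+h\sum_xN_x. \tag{1}$$
Let $\tilde K=K-\min\operatorname{spec}K$.

A *letter* is a symbol $\psi^+(z)$, $\psi^-(z)$ or $N(z)$, with $z=(x,\tau)\in X=\mathbb Z^d\times\mathbb R$. A *word* is a finite product of letters, where letters at different points of $X$ commute. The empty word is $1$. If $W=O_1(x_1,\tau_1)\cdots O_n(x_n,\tau_n)$ with $\tau_1\ge\dots\ge\tau_n$, set
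$$\langle W\rangle_{S,h,L}=\big\langle\Omega,\,O_{1,x_1}e^{-(\tau_1-\tau_2)\tilde K}O_{2,x_2}\cdots O_{n,x_n}\Omega\big\rangle .$$
Here $L$ is large enough that distinct sites of $W$ stay distinct in $\Lambda$.

### New results

**Theorem 1.** *There are coefficients $c_j(W)$, $j\ge0$, each bounded on words of bounded length, with the following property. For all $n,p\ge1$ there is $C=C(d,n,p)$ such that*
$$\limsup_{L\to\infty}\Big|\langle W\rangle_{S,h,L}-\sum_{j<p}c_j(W)S^{-j}\Big|\le C\big(S^{-p}+h^{1/20}\big) \tag{2}$$
*for all $S$, all $h\in(0,1]$, and all words $W$ of length at most $n$.*

*The $c_j$ are the coefficients of spin-wave theory, in the following sense. For fixed $h$ and $L$ with $hL^d\ge1$, $\langle W\rangle_{S,h,L}$ has an asymptotic expansion $\sum_jc_j^{h,L}(W)S^{-j}$, and*
$$c_j(W)=\lim_{h\downarrow0}\lim_{L\to\infty}c_j^{h,L}(W). \tag{3}$$
*In particular, the spin-wave series is infrared finite at every order.*

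**Theorem 2.** *Both $e(S)$ and $m(S)$ have asymptotic expansions to all orders in $1/S$. They begin*
$$e(S)=-d\Big(S+\frac\beta2\Big)^2+O(S^{-1}),\qquad m(S)=S-\alpha+O(S^{-2}).$$

We make no claim about convergence of these series or about positive temperature.

### Method

The leading-order approximation is analogous to that of Grillakis, Machedon and Margetis [18] for Bose gases. There one corrects a coherent state by a pair-excitation unitary chosen to cancel the $a^*a^*$ terms. A stability estimate for the exact equation then controls what remains.

Here the coherent state is the Néel state. Put $a_x=\psi_x^+$ for even $x$ and $a_x=\psi_x^-$ for odd $x$. At $g=0$ these are canonical bosons, and $K$ has the pair terms $a_xa_y+a_x^*a_y^*$. They are removed by
$$e^{-\mathcal B},\qquad \mathcal B=\tfrac12\sum_{x,y}\kappa(x-y)(a_xa_y-a_x^*a_y^*),\qquad \tanh2\hat\kappa=\frac b{1+h}.$$
The resulting quasi-free state is the leading term $c_0$.

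The Fock norm estimate of [18] is not uniform in the volume. We use a stability estimate for the equations satisfied by correlation functions (Proposition 8).

Combining such equations with infrared bounds is the strategy of [15, 17]. The new step is Proposition 7. The nonlinearity is the divergence of a current that is odd under space-time inversion, and odd solutions are small near the centre of inversion. We prove this by an induction on scales, in the spirit of large-scale elliptic regularity [19].

**Conventions.** Constants in $\lesssim$ depend only on $d$ and on the parameters $n,p,j,\ell,\eta$ of the statement at hand. The same holds for word lengths $n'$, which may change from line to line. We use the sup norm $|z|$ and put $\langle z\rangle=1+|z|$. Integrals over $X$ include the sum over sites.

## 2. A priori bounds

Call a word *pure* if it contains no letter $N$. The spin algebra gives
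$$[\psi_x^+,\psi_x^-]=\epsilon_x(1-gN_x),\qquad [N_x,\psi_x^\sigma]=-\sigma\epsilon_x\psi^\sigma_x, \tag{4}$$
$$\nu_x:=\tfrac12(\psi_x^+\psi_x^-+\psi_x^-\psi_x^+-1)=N_x-\tfrac g2N_x^2 . \tag{5}$$

**Proposition 3.** *Let $h|\Lambda|\ge1$. For every word $W$ and every pure word $A$ of length at most $n$, and every $f\ge0$,*
$$0\le\langle W\rangle\lesssim1,\qquad \sum_xf(x)\langle\psi^\sigma(x,\tau)A\rangle\lesssim\|f\|_{5/4}. \tag{6}$$

*Proof.* For $i=1,3$ put $\phi^i_x=\sqrt{2g}\,\epsilon_xS_x^i$ and $\phi^i(f)=\sum_x f(x)\phi_x^i$ for real $f$. Thus $\phi^1_x=a_x+a_x^*$. Write $\|O\|_{(n)}=\langle|O|^n\rangle^{1/n}$.

**Step 1: positivity.** Let $u$ be a unit vector in the 1–3 plane. There is a product eigenbasis of the operators $u\cdot\mathbf S_x$ in which every bond and site term of $K$ has nonpositive off-diagonal entries. To obtain it, rotate $u$ to the 3-axis and rotate the odd spins by $\pi$ about that axis. If the transverse field then has the wrong sign, rotate all spins by $\pi$ about that axis.

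For $u=e_1$ the field makes the matrix irreducible, so $\Omega$ is unique by Perron–Frobenius. Hence $\Omega\ge0$, up to a phase, in each of these bases. For $u=e_3$ we obtain the occupation basis, in which $a_x,a_x^*,N_x$ have nonnegative entries and $K$ is translation invariant. In particular $\langle W\rangle\ge0$.

In each basis,
$$\Omega(s_1)\,e^{-t_1\tilde K}(s_1,s_2)\cdots e^{-t_{n-1}\tilde K}(s_{n-1},s_n)\,\Omega(s_n)$$
is a probability distribution whose marginals all equal $\Omega^2$. So for operators $O_i$ diagonal in one such basis, Hölder's inequality gives
$$|\langle O_1(\tau_1)\cdots O_n(\tau_n)\rangle|\le\prod_i\|O_i\|_{(n)}. \tag{7}$$

**Step 2: Gaussian domination.** We claim that
$$\tilde K\ge\lambda\phi^i(f)-\lambda^2\chi_f\qquad(\lambda\in\mathbb R) \tag{8}$$
in two cases:

- $\sum f=0$ and $i\in\{1,3\}$, with $\chi_f=(f,(1-B)^{-1}f)$, where $B$ averages over nearest neighbours;
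- $f$ constant and $i=1$, with $\chi_f=\|f\|_2^2/h$.

The first case is the argument of [6, 8], which we recall because of the field. With $\xi_x=a_x-a_x^*$,
$$2dK=\sum_{\langle xy\rangle}\Big[\tfrac14(\phi^1_x-\phi^1_y)^2+\tfrac14(\phi^3_x-\phi^3_y)^2-\tfrac12\xi_x\xi_y\Big]+\sum_xV_x .$$
In the occupation basis, all the single-site matrices here are real and independent of $x$. Let $\mathcal E(v)$ be the ground state energy after replacing $\phi_x^i$ by $\phi_x^i-v_x$ in the squares.

Cut the torus into two halves across bonds. The operator takes the form $A\otimes1+1\otimes A'-\sum_r C_r\otimes C_r'$ with real matrices. Write a real ground state as a matrix, with singular value decomposition $UDV^T$, and use $UDU^T$ and $VDV^T$ as trial states. Cauchy–Schwarz gives
$$2\mathcal E(v)\ge\mathcal E(v^+)+\mathcal E(v^-),$$
where $v^\pm$ are the two reflected configurations.

Take a minimizer $v$ with the fewest bonds on which it is nonconstant. Cutting through such a bond would produce a minimizer with fewer, so $v$ is constant. Thus $\mathcal E(v)\ge\mathcal E(0)$ for all $v$. The choice $v=2\lambda(1-B)^{-1}f$ gives (8).

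For the second case, put $\Sigma^i=\sum_x\epsilon_xS_x^i$, so that $K+h\Sigma^3$ is rotation invariant. Subtracting $t\Sigma^1$ from $K$ therefore lowers the ground state energy by at most
$$(\sqrt{h^2+t^2}-h)S|\Lambda|\le t^2S|\Lambda|/(2h).$$
This is (8). Reversing the field by a rotation also gives
$$\tilde K\ge-2h\Sigma^3. \tag{9}$$

**Step 3: exponential tilting.** This is a version of Herbst's argument. Let $\Phi=\phi^i(f)$ and $F=e^{t\Phi}$, with $|t|\,\|f\|_\infty\le2$. Let $\langle\cdot\rangle_t$ be the expectation in $F\Omega/\|F\Omega\|$. In the basis of Step 1 with $u=e_i$,
$$\langle F\Omega,\tilde KF\Omega\rangle=\tfrac12\sum_{s\ne s'}|K_{ss'}|\,\Omega_s\Omega_{s'}(F_s-F_{s'})^2 .$$
For a transition on the bond $xy$ or at the site $x$,
$$(F_s-F_{s'})^2\lesssim t^2g\,\big(f(x)^2+f(y)^2\big)F_sF_{s'}.$$
The off-diagonal part of each term of $K$ has norm $\lesssim S$. Hence
$$\langle\tilde K\rangle_t\lesssim t^2\|f\|_2^2. \tag{10}$$

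In the two cases of Step 2, put $s_f=\chi_f^{1/4}\|f\|_2^{1/2}$, so that $s_f\ge\|f\|_\infty/2$. Then (8) and (10) give $|\langle\Phi\rangle_t|\lesssim|t|s_f^2$ for $|t|\le1/s_f$. Since $2\langle\Phi\rangle_t=\partial_t\log\langle e^{2t\Phi}\rangle$, we get $\langle e^{\pm2\Phi/s_f}\rangle\lesssim1$. Therefore $\|\Phi\|_{(n)}\lesssim s_f$.

Split a general $f$ into its mean $\bar f$ and pieces $f_r$ with Fourier support in $r\le|k|<2r$, for dyadic $r$. By Hölder and Hausdorff–Young,
$$\|f_r\|_2\lesssim r^{3d/10}\|f\|_{5/4},\qquad \|\bar f\|_2\le|\Lambda|^{-3/10}\|f\|_{5/4}.$$
Thus $s_{f_r}\lesssim r^{3d/10-1/2}\|f\|_{5/4}$, which is summable because $d\ge2$. Also $s_{\bar f}=h^{-1/4}\|\bar f\|_2\le\|f\|_{5/4}$. We conclude that
$$\|\phi^1(f)\|_{(n)}+\|\phi^3(f-\bar f)\|_{(n)}\lesssim\|f\|_{5/4}. \tag{11}$$

**Step 4: moments of $N$.** Let $Y=-|\Lambda|^{-1}\sum_x\phi_x^3$. By (9), $\tilde K\ge h|\Lambda|\sqrt{2S}\,Y$. So (10) gives $\langle Y\rangle_t\le C$ for $0\le t\le1$, and hence $\langle e^{2Y}\rangle\lesssim1$.

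By (11), the positive part of
$$-\phi_0^3=Y-\phi^3(\delta_0-|\Lambda|^{-1})$$
therefore has bounded moments of all orders. The event $N_0>3S/2$ is the event $-\phi_0^3>\sqrt{S/2}$, so its probability is $\lesssim S^{-n}$ for every $n$.

On the complementary event, $N_0\le4\nu_0$ by (5). Entrywise in the occupation basis, $0\le 2\nu_0\le(\phi_0^1)^2$. Since $N_0\le2S$, it follows that $\langle N_0^n\rangle\lesssim1$ for every $n$.

**Step 5: conclusion.** The operator $T_x=\phi_x^1+N_x$ dominates $a_x$, $a_x^*$ and $N_x$ entrywise in the occupation basis. So replacing every letter of $W$ by $T$ can only increase $\langle W\rangle$.

On the other hand, $T_x$ is a function of $u\cdot\mathbf S_x$ with $u\propto(\sqrt{2g},0,-1)$, so (7) applies. It is tridiagonal in the occupation basis with entries $\lesssim1+N_x$, so $\langle T_x^{2n}\rangle\lesssim\langle(1+N_x)^{2n}\rangle\lesssim1$. This proves the first bound in (6).

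For the second, dominate every $\psi^\pm$ by $\phi^1$ and use (7) and (11). ∎

## 3. The hierarchy

For neighbours $x,y$, let $J^\sigma_{xy}=N_y\psi_x^\sigma-N_x\psi_y^\sigma$. For antisymmetric $F$, put $\operatorname{div}F(x)=\frac1{2d}\sum_{y\sim x}F_{xy}$. Equations (1) and (4) give the exact equation of motion
$$\sigma\epsilon_x[K,\psi_x^\sigma]+((1+h-B)\psi^\sigma)_x=g\operatorname{div}J^\sigma(x). \tag{12}$$
Define
$$\mathcal L_\mu^\sigma=\sigma\epsilon\,\partial_\tau+1+\mu-B .$$

We need vector-valued solutions with matrix couplings. Let $V$ be a finite-dimensional normed space, let $\Gamma,M$ be linear maps of $V$, and let $U$ be $X$ or an open box in $X$.

**Definition.** A *solution on $U$ with parameters $(\Gamma,M)$* is a $V$-valued function $E$ of words in $U$, extended linearly, with the following three properties.

**(E1)** For every $n$, the norm $\|E\|_{n,U}=\sup\{|E(W)|:W\text{ in }U,\ |W|\le n\}$ is finite. For fixed types and sites, $E(O_1(x_1,\tau_1)\cdots O_n(x_n,\tau_n))$ is continuous on $\{\tau_1\ge\dots\ge\tau_n\}$.

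**(E2)** For all words $A,A'$, with $\nu(z)$ the combination of $\psi^\pm(z)$ in (5),
$$E(AN(z)A')=E(A\nu(z)A')+\tfrac12\Gamma E(AN(z)^2A').$$

**(E3)** For pure $A=\psi^{\sigma_1}(z_1)\cdots\psi^{\sigma_n}(z_n)$, the function $f(z)=E(\psi^\sigma(z)A)$ satisfies, as a distribution on $U$,
$$(\mathcal L_0^\sigma+M)f=\sum_{i:\,\sigma_i=-\sigma}\big[E(A_i)-\Gamma E(A_i^N)\big]\delta_{z_i}+\Gamma\operatorname{div}E(J^\sigma A).$$
Here $A_i$ is $A$ with its $i$-th letter deleted, and $A_i^N$ is $A$ with that letter replaced by $N(z_i)$.

We write $\|E\|_n=\|E\|_{n,X}$.

On $\Lambda\times\mathbb R$, the functional $\langle\cdot\rangle_{S,h,L}$ has these properties with $(\Gamma,M)=(g,h)$. Indeed, (E2) is (5). Property (E3) is (12) together with the jumps (4) caused by time ordering.

For fixed $S$, the functions in (E1) are Lipschitz uniformly in $L$, because commutators with $K$ are local. By Arzelà–Ascoli and a diagonal argument, every sequence $L\to\infty$ has a subsequence along which they all converge locally uniformly.

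We write $E_{g,h}$ for *any* such limit. It is a solution on $X$ with parameters $(g,h)$, and it satisfies (6).

**Lemma 4.** *Let $E$ be a solution on $U$.*

*(a) If $|E(A)|\le\delta$ for all pure words $A$ in $U$ with distinct times and $|A|\le2n$, then $\|E\|_{n,U}\lesssim\delta+\|\Gamma\|\,\|E\|_{2n,U}$.*

*(b) If $A$ is pure, then $W\mapsto E(WA)$ is a solution on every box in $U$ containing no point of $A$.*

*(c) Let $q$ be the midpoint of a bond at some time. Let $\theta_q$ act on words by sending each point $z$ to $2q-z$ and reversing the order of the letters. If $U$ is centred at $q$, then $E\circ\theta_q$ is a solution. Moreover $\theta_qJ^\sigma(q)=-J^\sigma(q)$, where $J^\sigma(q)$ is the current on that bond at that time, with either orientation.*

*The parameters in (b) and (c) are those of $E$.*

*Proof.* For (a), continuity removes the restriction to distinct times, and (E2) eliminates the letters $N$ one at a time. Part (b) holds because letters at different points commute.

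For (c), inversion through a bond midpoint exchanges the two sublattices and reverses time. It therefore preserves $\epsilon\,\partial_\tau$. It also preserves the form of $\nu$, of the contact terms, and of $\operatorname{div}J^\sigma$. Finally, it exchanges the endpoints of the bond, and $J^\sigma_{yx}=-J^\sigma_{xy}$. ∎

From now on $q,q'$ denote bond midpoints in space-time, and $Q(q,R)=\{z\in X:|z-q|<R\}$. The integral $\int dq$ sums over bonds and integrates over time.

## 4. Linear estimates

For $0\le\mu\le1$, put $\omega_\mu=\sqrt{(1+\mu)^2-b^2}$ and
$$\mathcal C_\mu(x,\tau)=\int e^{ik\cdot x}\,\frac{e^{-\omega_\mu|\tau|}}{2\omega_\mu}\,dk,\qquad \tilde{\mathcal L}^\sigma_\mu=-\sigma\epsilon\,\partial_\tau+1+\mu+B .$$
The function $\mathcal C_\mu$ vanishes for odd $x$, so convolution with it commutes with $\epsilon$. Since $\epsilon B=-B\epsilon$,
$$\tilde{\mathcal L}_\mu^\sigma\mathcal L_\mu^\sigma=\mathcal L_\mu^\sigma\tilde{\mathcal L}_\mu^\sigma=-\partial_\tau^2+(1+\mu)^2-B^2=:\mathcal D_\mu .$$
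Also $\mathcal D_\mu\mathcal C_\mu=\delta$. Hence the Green function of $\mathcal L_\mu^\sigma$ is
$$G^\sigma_\mu(z,w)=((1+\mu+B)\mathcal C_\mu)(z-w)-\sigma\epsilon_x(\partial_\tau\mathcal C_\mu)(z-w),\qquad z=(x,\tau).$$

Let $\nabla$ denote a nearest-neighbour difference. Let $\partial$ denote either $\partial_\tau$ or a difference along a sum of two unit lattice vectors.

**Lemma 5.** *At nonzero time differences, $|\partial^j\mathcal C_0(z)|\lesssim\langle z\rangle^{1-d-j}$, and*
$$|\nabla_w^jG^\sigma_\mu(z,w)|\lesssim\langle z-w\rangle^{1-d-j}\,(1+\sqrt\mu\,|z-w|)^{-3}\qquad(j=0,1). \tag{13}$$

*Proof.* Put $\boldsymbol\pi=(\pi,\dots,\pi)$. Then $\omega_\mu^2\asymp\mu+\operatorname{dist}(k,\{0,\boldsymbol\pi\})^2$. Say that a symbol has order $j$ if its $r$-th derivatives are $O(\omega_\mu^{j-r})$ for all $r$, uniformly in $\mu$.

The symbols $\omega_\mu$ and $e^{ik\cdot v}-1$, for even $v$, have order 1. So does $(e^{\pm ik_i}-1)(1+\mu+b)$: its first factor vanishes at $0$, and its second is $O(\omega_\mu^2)$ near $\boldsymbol\pi$.

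Let $s$ have order $j\ge0$. Cut $\int e^{ik\cdot x}s\,\omega_\mu^{-1}e^{-\omega_\mu|\tau|}dk$ smoothly into pieces with $\omega_\mu\asymp\lambda$, for dyadic $\lambda$ with $\sqrt\mu\lesssim\lambda\lesssim1$. Each piece has support of volume $\lesssim\lambda^d$. Integration by parts bounds it by $C_r\lambda^{d+j-1}(1+\lambda|z|)^{-r}$ for every $r$.

Summing over $\lambda$ proves the claims. The term $\partial_\tau\mathcal C_\mu$ in $G_\mu^\sigma$ already has order 1, so its difference needs no cancellation. ∎

In particular, for $\mu>0$ we have $\int|G_\mu^\sigma(z,w)|\,dw\lesssim\mu^{-1}$, and $f=G_\mu^\sigma\mathcal L_\mu^\sigma f$ for the functions in (E3) on $X$. We also need a local version.

**Lemma 6 (mean value estimate).** *Let $R\ge100$. There is a function $\rho_q$ supported in $Q(q,R/2)$, invariant under $w\mapsto2q-w$, with $\|\rho_q\|_1\lesssim1$. There are also kernels $G^{\sigma,R}$ with $|G^{\sigma,R}|\lesssim1$, such that the following holds.*

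*Let $f,F,u$ be bounded, with $F$ antisymmetric, and suppose that*
$$\mathcal L^\sigma_0f=\sum_iv_i\delta_{z_i}+\operatorname{div}F+u\quad\text{on }Q(q,R).$$
*Let $z\in Q(q,R/10)$ be a continuity point of $f$ whose time differs from those of the $z_i$. Then*
$$\Big|f(z)-\int\rho_qf-\sum_iG^{\sigma,R}(z,z_i)v_i\Big|\lesssim\frac{\langle z-q\rangle}R\|f\|_\infty+R^2\|u\|_\infty+\int_{|q'-q|<R/2}\frac{|F(q')|}{\langle z-q'\rangle^d}\,dq' .$$

*Proof.* Take a smooth even $\zeta$ on $\mathbb R^{d+1}$, equal to $1$ for $|z|\le\frac18$ and to $0$ for $|z|\ge\frac14$. Put $\mathcal C^R=\zeta(\cdot/R)\,\mathcal C_0$ and
$$\rho=\delta-\mathcal D_0\mathcal C^R=-[\mathcal D_0,\zeta(\cdot/R)]\,\mathcal C_0 .$$
This is an even function, supported on even sites with $R/10\le|z|\le R/3$.

Away from $z=0$, $\mathcal C_0$ is $C^2$ in $\tau$. Moreover, $1-B^2$ is a sum of second differences along even vectors. Lemma 5 and the Leibniz rule thus give $|\rho|\lesssim R^{-d-1}$ and $|\partial\rho|\lesssim R^{-d-2}$.

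Since $\mathcal L_0^\sigma+\tilde{\mathcal L}_0^\sigma=2$, we have the operator identity
$$1=\tfrac12\rho\,\tilde{\mathcal L}^\sigma_0+G^{\sigma,R}\mathcal L_0^\sigma,\qquad G^{\sigma,R}:=\tfrac12\rho+\tilde{\mathcal L}_0^\sigma\mathcal C^R .$$
The kernel $G^{\sigma,R}$ is supported in $|z-w|\le R/3$ and satisfies (13) with $\mu=0$. After summation by parts, it accounts for the terms involving $v_i$, $F$ and $u$.

Next, with $P=\frac12(1+B)\rho$,
$$\tfrac12\rho\,\tilde{\mathcal L}_0^\sigma f=P*f-\tfrac12\sigma\epsilon\,(\partial_\tau\rho)*f .$$
The last term is $\lesssim R^{-1}\|f\|_\infty$. The function $P$ equals $\rho/2$ on even sites and the neighbour average of $\rho/2$ on odd sites. Hence $|\nabla P|+|\partial_\tau P|\lesssim R^{-d-2}$.

Let $z_\pm$ be the endpoints of the bond $q$, and set $\rho_q(w)=\frac12[P(z_+-w)+P(z_--w)]$. This function has the required symmetry, and $\|P(z-\cdot)-\rho_q\|_1\lesssim\langle z-q\rangle/R$. ∎

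## 5. Regularity and stability

Bounding the current by a constant in Lemma 6 gives an error of order $\|\Gamma\|R$, which is useless beyond the scale $1/\|\Gamma\|$. The next proposition recovers the factor $R$ on all scales polynomial in $1/\|\Gamma\|$.

**Proposition 7.** *Fix an integer $\ell\ge0$. Let $E$ be a solution on $Q(q,R)$, and suppose that for some $0<\gamma\le1$,*
$$\|\Gamma\|\le\gamma,\qquad1\le R\le\gamma^{-\ell/2},\qquad R^2\|M\|\le\sqrt\gamma .$$
*Then*
$$|E(J^\sigma(q))|\lesssim R^{-1}\|E\|_{n',Q(q,R)},$$
*where $n'$ and the constant depend only on $d$ and $\ell$.*

We first record a consequence of the statement for a given $\ell$. Let $E$ be a solution on $U$ with $\|\Gamma\|\le\gamma$. Let $0<\varrho\le\gamma^{-\ell/2}$, $\varrho^2\|M\|\le\sqrt\gamma$, and $Q(q',\max(\varrho,1))\subset U$. Then, for every pure word $A$ in $U$ with points $z_1,\dots,z_n$,
$$|E(J^\sigma(q')A)|\lesssim\Big(\frac1\varrho+\sum_i\frac1{\langle q'-z_i\rangle}\Big)\|E\|_{n',U}. \tag{14}$$
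To see this, let $r=\min(\varrho,\min_i|q'-z_i|)$. If $r<1$, the bound is trivial. Otherwise apply the proposition to $E(\,\cdot\,A)$ on $Q(q',r)$, using Lemma 4(b).

*Proof of Proposition 7.* For $\ell=0$ we have $R=1$, and the claim is trivial. Assume it, and hence (14), for $\ell$. Let $E$ and $R$ satisfy the hypotheses for $\ell+1$.

By Lemma 4(c), replacing $E$ by $\frac12(E-E\circ\theta_q)$ leaves $E(J^\sigma(q))$ unchanged and does not increase the norms. So assume that $E$ is odd: $E\circ\theta_q=-E$.

**Claim.** For every $n$ and $1\le r\le R$,
$$\|E\|_{n,Q(q,r)}\lesssim\delta:=\Big(\frac rR+\sqrt\gamma\Big)\|E\|_{n',Q(q,R)}. \tag{15}$$

We may assume $R\ge100$ and $r\le R/10$, since otherwise this is trivial. Let $A$ be a pure word in $Q(q,R)$ with $|A|<2n$. Use (14) with $\varrho=\sqrt\gamma R/2\le\gamma^{-\ell/2}$. Since space-time has dimension $d+1$, for $z\in Q(q,r)$ we get
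$$\int_{|q'-q|<R/2}\frac{|E(J^\sigma(q')A)|}{\langle z-q'\rangle^d}\,dq'\lesssim\Big(\frac R\varrho+\log R\Big)\|E\|_{n',Q(q,R)}\lesssim\gamma^{-1/2}\|E\|_{n',Q(q,R)} .$$

Apply Lemma 6 to (E3), with $u=-Mf$. The current, the mass term and the terms $\Gamma E(A_i^N)$ all contribute $O(\delta)$. Thus, for $z\in Q(q,r)$ with time different from those of $A$,
$$E(\psi^\sigma(z)A)=E(\Psi^\sigma A)+\sum_{i:\,\sigma_i=-\sigma}G^{\sigma,R}(z,z_i)E(A_i)+O(\delta), \tag{16}$$
where $\Psi^\sigma=\int\rho_q(w)\psi^\sigma(w)\,dw$.

We now show that
$$|E(A'\,\Psi^{\sigma_1}\cdots\Psi^{\sigma_s})|\lesssim\delta \tag{17}$$
whenever $A'$ is a pure word in $Q(q,r)$ with distinct times and $|A'|+s\le2n$. We use induction on $|A'|$.

If $A'=1$, the left side is zero. Indeed, $E$ is odd, $\rho_q$ is invariant under inversion, and the integrated letters commute almost everywhere.

If $A'=\psi^\sigma(z)A''$, apply (16) under the integrals defining the factors $\Psi$. Up to $O(\delta)$, the letter $\psi^\sigma(z)$ is either replaced by $\Psi^\sigma$, or contracted with a letter of $A''$, or contracted with a factor $\Psi$. The respective coefficients are $1$, $G^{\sigma,R}(z,z_i)$ and $\int G^{\sigma,R}(z,w)\rho_q(w)\,dw$, and all are bounded. Each resulting term has the form (17) with a shorter $A'$ and no greater total length.

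This proves (17). Its case $s=0$ and Lemma 4(a) give the claim.

Finally, put $R_i=R^{i/(\ell+1)}$ for $0\le i\le\ell+1$. Each $R_i$ satisfies the hypotheses, and $R_i/R_{i+1}\ge\sqrt\gamma$. So (15) gives, for every $n$,
$$\|E\|_{n,Q(q,R_i)}\lesssim\frac{R_i}{R_{i+1}}\,\|E\|_{n',Q(q,R_{i+1})} .$$
Chaining these $\ell+1$ inequalities yields $\|E\|_{2,Q(q,1)}\lesssim R^{-1}\|E\|_{n',Q(q,R)}$. Both endpoints of the bond lie in $Q(q,1)$, so the induction is complete. ∎

**Proposition 8 (stability).** *Fix $n,j,\ell$. Let $E$ be a solution on $X$ with $\|\Gamma\|\le\gamma$ and $\|M\|\le\mu$, where $0<\gamma\le1$ and $\gamma^\ell\le\mu\le1$. Put*
$$Z_n=\sup\int|G_\mu^\sigma(z,w)|\,\big|(\mu-M)E(\psi^\sigma(w)A)\big|\,dw,$$
*where the supremum is over $\sigma$, $z$ and pure $A$ with $|A|<n$. Then*
$$\|E\|_n\lesssim|E(1)|+Z_{n'}+\gamma^j\|E\|_{n'} .$$

*Proof.* Use (13), and (14) with $\varrho=\gamma^{1/4}\mu^{-1/2}$. For pure $A$ with $|A|<2n$, they give
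$$\int|\nabla G^\sigma_\mu(z,q)|\,|E(J^\sigma(q)A)|\,dq\lesssim\Big(\frac1{\varrho\sqrt\mu}+\log\frac2\mu\Big)\|E\|_{n'}\lesssim\gamma^{-1/4}\|E\|_{n'} .$$
To obtain the logarithm, split the integral containing $\langle q-z_i\rangle^{-1}$ according to whether $q$ is closer to $z$ or to $z_i$. Each part is $\lesssim\int\langle w\rangle^{-d-1}(1+\sqrt\mu|w|)^{-3}dw$.

Add $(\mu-M)f$ to both sides of (E3) and apply $G^\sigma_\mu$. For distinct times this gives
$$|E(\psi^\sigma(z)A)|\lesssim\sum_i|E(A_i)|+Z_{2n}+\sqrt\gamma\,\|E\|_{n'} .$$
Induction on the length and Lemma 4(a) yield
$$\|E\|_n\lesssim|E(1)|+Z_{2n}+\sqrt\gamma\,\|E\|_{n'} .$$
Iterate this inequality $2j$ times. ∎

## 6. Proof of Theorem 1

### Step 1: coefficients at fixed field

Say that a scalar functional $D$ *has source $F$* if it satisfies (E1)–(E3) on $X$ with $M=h$ and with $\Gamma D$ replaced by $F$ throughout. This relation is linear in $(D,F)$, and $E_{g,h}$ has source $gE_{g,h}$.

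Apply $G_h^\sigma$ to (E3), induct on the length, and use (E2). This gives the crude bound
$$\|D\|_n\lesssim|D(1)|+h^{-1}\|F\|_{2n+1}. \tag{18}$$

Set $\mathcal R_0(g)=E_{g,h}$ and $c^h_{-1}=0$. Suppose inductively that:

- $\mathcal R_p(g)$ has source $c^h_{p-1}+g\mathcal R_p(g)$;
- its value on the empty word is $\delta_{p0}$;
- $\|\mathcal R_p(g)\|_n\lesssim h^{-p}$ for all $n$.

For $p=0$ this holds by (6). By (18),
$$\|\mathcal R_p(g)-\mathcal R_p(g')\|_n\lesssim(g+g')h^{-p-1}.$$
So $\mathcal R_p(g)$ converges in every norm as $g\to0$. Its limit $c_p^h$ is independent of the choices of $E_{g,h}$ and has source $c_{p-1}^h$.

The functional $\mathcal R_{p+1}=(\mathcal R_p-c_p^h)/g$ has source $\mathcal R_p=c_p^h+g\mathcal R_{p+1}$. By (18), its norms are $\lesssim h^{-p-1}$. This closes the induction and gives
$$E_{g,h}=\sum_{j<p}c_j^hg^j+g^p\mathcal R_p(g),\qquad \|c_p^h\|_n+\|\mathcal R_p(g)\|_n\lesssim h^{-p}. \tag{19}$$
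It is important that the exponent of $h$ does not depend on $n$.

The same argument works on the torus when $hL^d\ge1$, using the periodized Green function. Its supremum and its $L^1$ norm are bounded in terms of $h$ alone. We obtain coefficients $c_j^{h,L}$ and remainders that are bounded uniformly in $L$.

Let $(c_j')_{j<p}$ be a limit point of $(c_j^{h,L}(W))_{j<p}$ as $L\to\infty$. Comparing with (19) along a further subsequence gives $\sum_{j<p}(c_j'-c_j^h(W))g^j=O_h(g^p)$. Therefore
$$\lim_{L\to\infty}c_j^{h,L}(W)=c_j^h(W). \tag{20}$$

### Step 2: the infrared loss is smaller than any power

We claim that, for every $\eta>0$,
$$\|c_p^h\|_n+\|\mathcal R_p(g)\|_n\lesssim h^{-\eta}. \tag{21}$$

Let $p\ge1$, $\gamma=h^{\eta/p}$ and $t=\gamma/2$. Suppose first that $g\le t$. Give $\mathbb R^{p+1}$ the maximum norm, and consider
$$E=\big(c_0^h,\ tc_1^h,\ \dots,\ t^{p-1}c^h_{p-1},\ t^p\mathcal R_p(g)\big).$$
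By Step 1 this is a solution with $M=h$ and
$$\Gamma(v_0,\dots,v_p)=t\,(0,v_0,\dots,v_{p-1})+g\,(0,\dots,0,v_p).$$
Thus $\|\Gamma\|\le\gamma$ and $|E(1)|=1$.

Apply Proposition 8 with $\mu=h$, so that $Z_{n'}=0$. Take $\ell\ge p/\eta$ and $j\ge p^2/\eta$. By (19),
$$\|E\|_n\lesssim1+\gamma^jh^{-p}\lesssim1 .$$
Hence $\|\mathcal R_p(g)\|_n\lesssim t^{-p}$ for $g\le t$. Also $\|c_i^h\|_n\lesssim t^{-i}$ for $i\le p$, where the case $i=p$ follows by letting $g\to0$.

For $g>t$, the bound $\|\mathcal R_p(g)\|_n\lesssim t^{-p}$ follows from (6) and $\mathcal R_p=g^{-p}(E_{g,h}-\sum_{i<p}c_i^hg^i)$. This proves (21).

### Step 3: continuity in the field

We claim that, for every $\eta>0$,
$$\|E_{g,h}-E_{g,h'}\|_n\lesssim h^{1/10}\qquad\text{if }0<h'\le h\text{ and }g\le h^\eta. \tag{22}$$

By (6) we may assume $h\le\frac14$. The pair $E=(E_{g,h}-E_{g,h'},\ \sqrt h\,E_{g,h'})$ is a solution with $\Gamma=g$ and
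$$M=\begin{pmatrix}h&(h-h')/\sqrt h\\0&h'\end{pmatrix},\qquad\|M\|\le\mu:=2\sqrt h .$$
The second bound in (6), together with (13), gives
$$Z_{n'}\lesssim\mu\sup_{z,\sigma}\int\big\|G^\sigma_\mu(z,(\cdot,\tau))\big\|_{5/4}\,d\tau\lesssim\mu\sum_{r=1,2,4,\dots}\frac{r^{2-d/5}}{(1+\sqrt\mu\,r)^3}\lesssim\mu^{1/5}.$$
Also $|E(1)|=\sqrt h$ and $\|E\|_{n'}\lesssim1$. Proposition 8 with $\gamma=h^\eta$ and $j=\ell=\lceil1/\eta\rceil$ proves (22).

### Step 4: convergence of the coefficients

Fix $j$, and put $p=3j+1$ and $\eta=1/(9p)$. Let $h/2\le h'\le h$ and $g\le h^\eta$. By (19), by (21) with exponent $1/90$, and by (22),
$$\Big\|\sum_{i<p}(c_i^h-c_i^{h'})g^i\Big\|_n\lesssim h^{1/10}+g^ph^{-1/90}\lesssim h^{1/10}.$$
Use this at the spins $S_0,2S_0,\dots,pS_0$, where $S_0=\lceil h^{-\eta}\rceil$. Inverting a fixed Vandermonde matrix gives
$$\|c_j^h-c_j^{h'}\|_n\lesssim S_0^jh^{1/10}\lesssim h^{1/20}.$$
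Summing dyadically, we find that $c_j=\lim_{h\downarrow0}c_j^h$ exists, and
$$\|c_j^h-c_j\|_n\lesssim h^{1/20},\qquad\|c_j\|_n\lesssim1. \tag{23}$$
With (20), this proves (3).

### Step 5: conclusion

For $g\ge1$, (2) follows from (6) and (23). For $g<1$, put $h_1=\max(h,g^{20p})$.

If $h<h_1$, then (22) with $\eta=1/(20p)$ lets us replace $E_{g,h}$ by $E_{g,h_1}$, at a cost $O(g^{2p})$. Expand $E_{g,h_1}$ by (19) with $p+1$ in place of $p$. By (21), the remainder is
$$\lesssim g^{p+1}h_1^{-1/(20p)}\le g^p .$$
By (23), replacing each $c_j^{h_1}$ by $c_j$ and dropping the term $j=p$ costs $O(h^{1/20}+g^p)$.

These bounds hold for every subsequential limit $E_{g,h}$, which proves (2). ∎

## 7. Proof of Theorem 2

The field changes the ground state energy per site by at most $2dS^2h$. Hence (1), lattice symmetry and Theorem 1 give, to all orders,
$$m(S)\sim S-\sum_jg^jc_j(N_x),$$
$$e(S)\sim-dS^2+2dS\sum_jg^j\,c_j\Big(N_x-\frac g2N_xN_y-\frac12\big(\psi^+_x\psi_y^-+\psi_x^-\psi_y^+\big)\Big). \tag{24}$$
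Here $x\sim y$ and all times are equal. It remains to compute the first terms.

**Order zero.** The functional $c_0^h$ has source $0$. By (E2) and (E3), it identifies $N$ with $\nu$ and obeys Wick's rule with
$$c_0^h(\psi^\sigma(z)\psi^{-\sigma}(w))=G^\sigma_h(z,w),\qquad c_0^h(\psi^\sigma(z)\psi^\sigma(w))=0 .$$
This is the pair-excitation state of §1. Put
$$\alpha_h=c_0^h(N_x)=\int\frac{1+h}{2\omega_h}\,dk-\frac12,\qquad \Delta_h=c_0^h(\psi_x^\sigma\psi_y^{-\sigma})=\int\frac{b^2}{2\omega_h}\,dk .$$
As $h\downarrow0$, these converge to $\alpha$ and $\Delta=\alpha+\beta/2$. Wick's rule gives
$$c_0(N_x^2)=2\alpha^2+\alpha,\qquad c_0(N_xN_y)=\alpha^2+\Delta^2 .$$

**Order one.** The functional $c_1^h$ has source $c_0^h$, and $c_1^h(1)=0$. Write $G=G_h^\sigma$. By Wick's rule,
$$\operatorname{div}c_0^h\big(J^\sigma\psi^{-\sigma}(w)\big)=(\alpha_h-\Delta_h)(1-B)G(\cdot,w).$$
So (E3) yields
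$$c_1^h(\psi^\sigma(z)\psi^{-\sigma}(w))=-\alpha_hG(z,w)+(\alpha_h-\Delta_h)\,[G(1-B)G](z,w).$$

At equal times, the terms of $G(1-B)G$ that are odd in $\partial_\tau$ vanish. The remaining terms have spatial Fourier symbol
$$\int_{\mathbb R}\frac{(1+h+b)^2(1-b)-k_0^2(1+b)}{(k_0^2+\omega_h^2)^2}\,\frac{dk_0}{2\pi}=\frac{(1+h+b)^2(1-b)}{4\omega_h^3}-\frac{1+b}{4\omega_h}.$$
This symbol is $O(1/\omega)$, which is integrable, and it tends to $0$ almost everywhere as $h\downarrow0$.

Therefore $c_1=-\alpha c_0$ on equal-time words $\psi^\sigma\psi^{-\sigma}$. In particular $c_1(\psi_x^\sigma\psi_y^{-\sigma})=-\alpha\Delta$, and (E2) gives
$$c_1(N_x)=c_1(\nu_x)+\tfrac12c_0(N_x^2)=-\alpha\big(\alpha+\tfrac12\big)+\alpha^2+\tfrac\alpha2=0 .$$
Thus $m(S)=S-\alpha+O(S^{-2})$.

The sum in (24) equals
$$(\alpha-\Delta)-\frac g2(\alpha-\Delta)^2+O(g^2)=-\frac\beta2-\frac{g\beta^2}8+O(g^2).$$
Hence $e(S)=-dS^2-d\beta S-d\beta^2/4+O(S^{-1})$. ∎

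## References

1. P. W. Anderson, Phys. Rev. 83 (1951), 1260.
2. P. W. Anderson, Phys. Rev. 86 (1952), 694.
3. R. Kubo, Phys. Rev. 87 (1952), 568.
4. T. Oguchi, Phys. Rev. 117 (1960), 117.
5. C. J. Hamer, W. Zheng, P. Arndt, Phys. Rev. B 46 (1992), 6276.
6. F. J. Dyson, E. H. Lieb, B. Simon, J. Stat. Phys. 18 (1978), 335.
7. E. J. Neves, J. F. Perez, Phys. Lett. A 114 (1986), 331.
8. T. Kennedy, E. H. Lieb, B. S. Shastry, J. Stat. Phys. 53 (1988), 1019.
9. T. Koma, H. Tasaki, Commun. Math. Phys. 158 (1993), 191.
10. *Establishing Néel order in the square-lattice antiferromagnetic Heisenberg model: a bootstrap proof*, arXiv:2611.03241.
11. M. Correggi, A. Giuliani, J. Stat. Phys. 149 (2012), 234.
12. M. Correggi, A. Giuliani, R. Seiringer, Commun. Math. Phys. 339 (2015), 279.
13. A. Klippel, *Free-energy asymptotics of the two-dimensional quantum Heisenberg ferromagnet*, arXiv:2608.25506.
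14. N. Benedikter, *Interaction corrections to spin-wave theory in the large-S limit of the quantum Heisenberg ferromagnet*, Math. Phys. Anal. Geom. 20 (2017); arXiv:1604.02548.
15. J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb, T. Spencer, Commun. Math. Phys. 78 (1981), 545.
16. T. Balaban, M. O'Carroll, Commun. Math. Phys. 199 (1999), 493.
17. A. Giuliani, S. Ott, *Low temperature asymptotic expansion for classical O(N) vector models*, arXiv:2302.07299.
18. M. Grillakis, M. Machedon, D. Margetis, *Second-order corrections to mean field evolution of weakly interacting Bosons, I*, Commun. Math. Phys. 294 (2010), 273.
19. M. Avellaneda, F.-H. Lin, Comm. Pure Appl. Math. 40 (1987), 803.
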